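\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm,a4paper]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\bp}{\mathbf p}
\newcommand{\bj}{\mathbf j}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The sharp mass threshold for the focusing mass-critical biharmonic NLS with mixed dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
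We study the focusing biharmonic Schr\"odinger equation with mixed dispersion at the mass-critical exponent in dimensions $1\le N\le4$. We prove that every $L^2$ solution with mass below that of the ground state is global, whatever the sign of the second-order dispersion, and that it scatters when this dispersion is nonpositive. No symmetry or additional regularity is assumed. At the ground state mass, the only obstruction is convergence to a ground state along a sequence of times. The equation has no Galilean invariance. We replace it by an improvement of the sharp Gagliardo--Nirenberg inequality, in which the product of the momentum and the mass current is subtracted from the kinetic energy with no loss in the constant.
\end{abstract}

\section{Introduction}

We consider the Cauchy problem for the focusing biharmonic NLS with mixed dispersion,
\begin{equation}\label{E}
\begin{cases}
i\partial_t\psi-\Delta^2\psi-\mu\Delta\psi+|\psi|^{p-2}\psi=0,&(t,x)\in\R\times\R^N,\\
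\psi(0,x)=\psi_0(x),
\end{cases}
\end{equation}
where $\mu\in\R$ and $p>2$. The model was proposed in \cite{K,KS} for laser beams with fourth-order dispersion. It conserves the mass $\|\psi\|_2^2$ and the energy
\[
\Psi_{\mu,p}(u)=\frac12\|\Delta u\|_2^2-\frac\mu2\|\nabla u\|_2^2-\frac1p\|u\|_p^p .
\]
Standing waves with prescribed mass are the critical points of $\Psi_{\mu,p}$ on a sphere $\|u\|_2=a$; see \cite{BCGJ} for $\mu<0$ and \cite{FJMM,SYZ} for $\mu>0$. For $\mu>0$ and $p>\overline p:=2+\frac8N$, Sun, Yao and Zhang \cite{SYZ} use such waves to describe a set of $H^2$ data with global solutions. This raises the question of how far standing waves determine the dynamics at a prescribed mass.

The question takes its sharpest form at $p=\overline p$, which we assume from now on. The scaling
\begin{equation}\label{scal}
(\mu,\psi(t,x))\mapsto(L^2\mu,\,L^{N/2}\psi(L^4t,Lx))
\end{equation}
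then maps solutions to solutions and preserves the mass. We write the sharp Gagliardo--Nirenberg inequality as
\begin{equation}\label{GN}
\|u\|_p^p\le\cC\|u\|_2^{8/N}\|\Delta u\|_2^2,\qquad\cC=\frac p2(a^*)^{-8/N}.
\end{equation}
It has optimizers \cite{BL}. Let $\cG$ be the set of those with $\|Q\|_2=a^*$, which we call \emph{ground states}. Each $Q\in\cG$ gives a standing wave $e^{i\omega t}Q$ of \eqref{E} with $\mu=0$. By \eqref{GN}, $H^2$ solutions with $\|\psi_0\|_2<a^*$ are global \cite{FIP}. For $N\ge2$ and $\mu\le0$, radial solutions of negative energy blow up \cite{BL,LD}. One expects $a^*$ to be the threshold for global existence in the critical space $L^2$, and for scattering when $\mu\le0$. For the second-order NLS this is Dodson's theorem \cite{D2}. For the focusing equation \eqref{E}, the known results fall into three cases.

Case $(i)$: $N\ge5$, $\mu=0$. Pausader and Shao \cite{PS} proved scattering in $L^2$ below $a^*$ for radial data. For general data they proved it below a fraction of $a^*$.

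Case $(ii)$: $N\le4$. The regularity argument of \cite{PS} needs $N\ge5$, and we know of no large data result in $L^2$. Global results slightly below $H^2$ come from the $I$-method; see \cite{VD} and its references.

Case $(iii)$: $p>\overline p$, $\mu\le0$, data in $H^2$. Komada \cite{Ko} proved scattering without symmetry below a non-optimal threshold. Inui, Komada and Nishimura \cite{IKN} reached the ground state threshold for $N\ge2$ and energy-subcritical $p\ge2+\frac8{N-1}$. Their variational argument does not extend to $p=\overline p$.

The obstacle to the sharp threshold is the absence of Galilean invariance. Define the momentum, the mass current and the reduced kinetic energy by
\[
P(u)=\int\xi|\hat u|^2d\xi,\qquad J(u)=\int|\xi|^2\xi|\hat u|^2d\xi,\qquad
\cD(u)=\|\Delta u\|_2^2-\frac{P(u)\cdot J(u)}{\|u\|_2^2}.
\]
If $\mu=0$ and $x(t)$ is the center of mass, then formally
\[
\frac d{dt}\int(x-x(t))\cdot\im(\overline\psi\nabla\psi)\,dx=4\Big(\cD(\psi)-\frac2p\|\psi\|_p^p\Big).
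\]
Inequality \eqref{GN} does not give the sign of the right-hand side. Nor does it help to apply \eqref{GN} to $e^{ib\cdot x}u$. If $|\hat u|^2$ is concentrated near two points $\pm\xi_0$ with unequal weights, then $\cD(u)<\|\Delta(e^{ib\cdot x}u)\|_2^2$ for every $b$.

\subsection{Main results}

By a solution on an interval $I$ we mean a function in $C(I;L^2)\cap L^p_{\rm loc}(I;L^p)$ that satisfies Duhamel's formula. Put $U_\mu(t)=e^{-it(\Delta^2+\mu\Delta)}$ and $\mu_+=\max\{\mu,0\}$. A solution \emph{scatters} forward, or backward, if it is global in that direction and $U_\mu(-t)\psi(t)$ converges in $L^2$.

\begin{theorem}\label{T1}
Let $1\le N\le4$, $p=2+\frac8N$, $\mu\in\R$ and $0<a<a^*$. Let $\psi_0\in L^2(\R^N)$ satisfy $\|\psi_0\|_2\le a$.

$(i)$ Problem \eqref{E} has a unique global solution, and for every interval $I$,
\begin{equation}\label{bound}
\int_I\int_{\R^N}|\psi|^p\,dx\,dt\le C(N,a)\,(1+\mu_+^2|I|).
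\end{equation}

$(ii)$ If $\mu\le0$, then $\psi$ scatters in both time directions.

$(iii)$ The threshold is sharp: for every $\mu\in\R$, estimate \eqref{bound} fails when $a=a^*$.
\end{theorem}

For positive dispersion there are standing waves with norm below $a^*$ \cite{FJMM}. Hence the linear growth in \eqref{bound} cannot be removed. Next we describe what happens at the threshold.

\begin{theorem}\label{T2}
Let $1\le N\le4$ and $p=2+\frac8N$. Let $\psi$ be a solution with $\|\psi_0\|_2=a^*$ and maximal forward time $T$. Suppose that $T<\infty$, or that $\mu\le0$ and $\psi$ does not scatter forward. Then there are $t_n\to T$, $L_n>0$, $x_n\in\R^N$ and $Q\in\cG$ such that
\[
\mu L_n^{-2}\to0\quad\text{and}\quad L_n^{-N/2}\psi(t_n,x_n+\cdot/L_n)\to Q\ \text{ in }L^2 .
\]
In particular, if $\mu<0$, every solution with $\psi_0\in H^2$ and $\|\psi_0\|_2=a^*$ scatters.
\end{theorem}

Both results rest on the following inequality, which has the same constant as \eqref{GN}.

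\begin{theorem}\label{T3}
Let $1\le N\le4$ and $p=2+\frac8N$. Then every $u\in H^2(\R^N)\setminus\{0\}$ satisfies
\begin{equation}\label{IGN}
\|u\|_p^p\le\cC\|u\|_2^{8/N}\,\cD(u).
\end{equation}
If $\|u_n\|_2\to a^*$ and the ratio of the two sides tends to $1$, then a subsequence of $\{u_n\}$ converges in $H^2$, up to translations and $L^2$-dilations, to an element of $\cG$.
\end{theorem}

\begin{remark}
The restriction $N\le4$ enters Theorem \ref{T3} through the embedding $H^1\subset L^p$. We do not settle the sharp threshold for $N\ge5$, nor the scattering threshold for $\mu>0$.
\end{remark}

To prove Theorem \ref{T3}, we apply \eqref{GN} to the real parts of $e^{i\theta}e^{ib\cdot x}u$ for one suitable $b$, and average over $\theta$. This yields a gain that measures the asymmetry of $|\hat u|^2$, and the gain pays for the term $P\cdot J$. Testing a sharp inequality on phase modulations goes back to Banica \cite{Ba}.

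For the dynamics we use minimal solutions as in \cite{TVZ,KTV}. We also borrow Dodson's long-time Strichartz estimates and his idea of smoothing the frequency scale \cite{D1,D2}; our form of these estimates is close to that of \cite{KV}. Since \eqref{IGN} is hard to combine with a frequency truncation, we use two virial arguments. The first is truncated in frequency and uses no sharp constant. It shows that some minimal solution lies in $H^2$. The second is an interaction estimate in the style of Dodson and Murphy \cite{DM}, and excludes that solution by \eqref{IGN}.

Section 2 collects preliminary results, and Section 3 proves Theorem \ref{T3}. Section 4 contains the interaction estimate. Minimal solutions are constructed in Section 5. In Section 6 we prove their rigidity and deduce Theorems \ref{T1} and \ref{T2}.

\section{Preliminary results}

Throughout, $1\le N\le4$ and
\[
p=2+\tfrac8N\ge4,\qquad p_0=2+\tfrac4N,\qquad r=\tfrac{2N}{N-1}\in(2,\infty],\qquad F(u)=|u|^{p-2}u .
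\]
We write $L^qL^s(I)$ for $L^q(I;L^s(\R^N))$ and $L^q(I)$ for $L^qL^q(I)$. The multiplier $P_{\le K}$ has symbol $\varphi(\xi/K)$, where $\varphi$ is smooth and radial, equals $1$ for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. We set $P_{>K}=1-P_{\le K}$ and $P_K=P_{\le K}-P_{\le K/2}$. Sums over frequencies are dyadic. Define
\[
X(K,I)=\|P_{>K}u\|_{L^\infty L^2(I)}+\|P_{>K}u\|_{L^p(I)}+K^{1/2}\|P_{>K}u\|_{L^4L^r(I)} .
\]

\begin{lemma}\label{Str}
Let $\mu_+^2|I|\le1$, $t_0\in I$ and $i\partial_tu=\Delta^2u+\mu\Delta u+h_1+h_2$. With constants depending only on $N$, we have on $I$
\begin{align}
\|u\|_{L^\infty L^2}+\|u\|_{L^p}&\lesssim\|u(t_0)\|_2+\|h_1+h_2\|_{L^{p'}},\label{S1}\\
X(K,I)&\lesssim\|P_{>K}u(t_0)\|_2+\|P_{>K}h_1\|_{L^{p'}}+K^{-1/2}\|P_{>K}h_2\|_{L^{4/3}L^{r'}},\label{S2}\\
\|U_\mu P_Lf\|_{L^{p_0}}&\lesssim(L^2+|\mu|)^{-1/p_0}\|P_Lf\|_2.\label{S3}
\end{align}
\end{lemma}

\begin{proof}
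These estimates are essentially in \cite{BKS,P}; we check their uniformity in $\mu$. If $L^2\ge4\mu$, the Hessian of $|\xi|^4-\mu|\xi|^2$ has eigenvalues comparable to $L^2+|\mu|$ on the support of $P_L$. Stationary phase then gives, for all $t$,
\begin{equation}\label{disp}
\|U_\mu(t)P_L\|_{L^1\to L^\infty}\lesssim\big((L^2+|\mu|)|t|\big)^{-N/2}.
\end{equation}
If $L^2<4\mu$ and $\mu^2|t|\le1$, then \eqref{disp} follows from the trivial bound $L^N$. Summing the smaller of the two bounds over $L$ gives $\|U_\mu(t)\|_{L^1\to L^\infty}\lesssim|t|^{-N/4}$ for $\mu_+^2|t|\le1$. The theorem of Keel and Tao \cite{KT} now yields \eqref{S1}. Applied to \eqref{disp}, it yields \eqref{S3} and a gain of $L^{-1/2}$ for the pair $(4,r)$. We sum over $L>K$ and use the Christ--Kiselev lemma \cite{CK} for the mixed pairs. This gives \eqref{S2}.
\end{proof}

For $s\in[-\infty,\infty]$ let $\cT h(t)=i\int_s^tU_\mu(t-t')h(t')\,dt'$.

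\begin{lemma}\label{stab}
$(i)$ Let $\mu_+^2|I|\le1$, $s\in\overline I$, $f\in L^2$ and $\|w\|_{L^p(I)}\le A$. There is $C_A$ with the following property. If $e:=\|w-U_\mu f-\cT F(w)\|_{L^p(I)}\le1/C_A$, then the equation $u=U_\mu f+\cT F(u)$ has a solution with $\|u-w\|_{L^p(I)}\le C_Ae$. Solutions in $L^p(I)$ are unique.

$(ii)$ Let $\mu_n\to\mu\le0$, $(\mu_n)_+^2|I_n|\le1$, $s_n\in I_n$ and $s_n\to s$. Define $\cT_n$ with $\mu_n$ and $s_n$. For fixed $f\in L^2$ and $h\in L^{p'}(\R)$, both $(U_{\mu_n}-U_\mu)f$ and $(\cT_n-\cT)h$ tend to $0$ in $L^p(I_n)$. So does $(\cT_n^*-\cT^*)h$ if $h$ is supported in $I_n$ for large $n$.
\end{lemma}

\begin{proof}
$(i)$ We have $|F(u)-F(w)|\lesssim(|u|+|w|)^{p-2}|u-w|$. Split $I$ into $O(1+A^p)$ intervals on which $\|w\|_{L^p}$ is small. Apply \eqref{S1} and the contraction principle on each of them, starting from $s$.

$(ii)$ By \eqref{S1} and density, we may take $f=g$ and $h=\theta(t)g(x)$, with $\theta\in C_c(\R)$ and $\hat g\in C_c^\infty(\R^N\setminus\{0\})$. For large $n$, \eqref{disp} gives $\|U_{\mu_n}(t)g\|_p\lesssim(1+|t|)^{-4/p}$ for all $t$. The claims follow from Minkowski's inequality and dominated convergence.
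\end{proof}

The usual local theory follows. Each datum in $L^2$ has a unique maximal solution, and the mass is conserved. The $L^p$ norm diverges at a finite endpoint of the maximal interval. If $\mu\le0$, a finite $L^p$ norm implies scattering. On compact intervals the solution depends continuously on $(\mu,\psi_0)\in(-\infty,0]\times L^2$, in $L^p$ and in $L^\infty L^2$. Since $\|\nabla^2F(u)\|_{p'}\lesssim\|u\|_p^{p-2}\|\nabla^2u\|_p$, a solution that lies in $H^2$ at one time is continuous in $H^2$. Its energy is then conserved.

\begin{lemma}\label{inv}
Let $I$ be bounded, $\mu_+^2|I|\le1$, $\|f\|_2\le A$ and $\|U_\mu f\|_{L^p(I)}\ge\delta$. Then there are $L$ and $(t,x)\in I\times\R^N$ such that, with constants depending on $A$ and $\delta$,
\[
|\mu|+|I|^{-1/2}\lesssim L^2\quad\text{and}\quad|P_LU_\mu(t)f(x)|\gtrsim L^{N/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{S3} and Bernstein's inequality, $\|U_\mu P_Lf\|_{L^p(I)}^p\lesssim\min\{L^2/|\mu|,L^4|I|\}$. Choose a dyadic $M$ with $M^2\sim\eta(|\mu|+|I|^{-1/2})$, where $\eta$ is small. Then $w=U_\mu P_{>M}f$ satisfies $\|w\|_{L^p(I)}\ge\delta/2$. Let $\beta=\sup_{L\ge M}L^{-N/2}\|U_\mu P_Lf\|_{L^\infty(I)}$. Then $|P_{\le K}w|\le C\beta K^{N/2}$ for every $K$. Hence $|P_{>K}w|>C\beta K^{N/2}$ wherever $|w|>2C\beta K^{N/2}$. Chebyshev's inequality and \eqref{S3} give
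\[
\|w\|_{L^p}^p\lesssim\sum_K(\beta K^{N/2})^{p-p_0}\|P_{>K}w\|_{L^{p_0}}^{p_0}
\lesssim\beta^{4/N}\sum_K\Big(\sum_{L>K}(K/L)^{2/p_0}\|P_Lf\|_2\Big)^{p_0}\lesssim\beta^{4/N}.
\]
Thus $\beta\gtrsim1$.
\end{proof}

Finally we recall the local conservation laws; see \cite{P,BL}. If $u$ is a solution and $v=P_{\le K}u$, then
\[
i\partial_tv=\Delta^2v+\mu\Delta v-F(v)+\cE,\qquad\cE=F(v)-P_{\le K}F(u).
\]
Let $\bp=\im(\bar v\nabla v)$ and $\bj=\im(\Delta v\nabla\bar v)$, so that $\int\bp=P(v)$ and $\int\bj=J(v)$. Subscripts denote derivatives, and repeated indices are summed. For real $\phi$ and $\zeta$ such that $\phi$, $\nabla\zeta$ and all their derivatives are bounded, integration by parts gives
\begin{align}
\frac d{dt}\int\phi|v|^2&=\int\nabla\phi\cdot(4\bj-2\mu\bp)+2\int\Delta\phi\im(\bar v\Delta v)+2\int\phi\im(\bar v\cE),\label{mass}\\
\frac d{dt}\int\nabla\zeta\cdot\bp&=\int\zeta_{jk}\big(4\bar v_{jl}v_{kl}-2\mu\bar v_jv_k\big)-\frac8{Np}\int\Delta\zeta|v|^p+\mathcal R\notag\\
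&\quad+\re\int\overline\cE\,(2\nabla\zeta\cdot\nabla v+\Delta\zeta\,v),\label{mom}
\end{align}
where $|\mathcal R|\lesssim\int|\nabla^4\zeta|(|\nabla v|^2+|\mu||v|^2)+\int|\nabla^6\zeta||v|^2$. If $u\in C([0,T];H^2)$, then $v\to u$ in $C([0,T];H^2)$ and $\cE\to0$ in $C([0,T];L^2)$ as $K\to\infty$. In that case both identities hold for $u$, with $\cE=0$.

\section{The improved Gagliardo--Nirenberg inequality}

Let $k=4/N$, so that $p/2=1+k$. For $\|v\|_2=1$ we write $\langle g\rangle=\int g(\xi)|\hat v(\xi)|^2d\xi$. We use the following constants.
\[
\begin{array}{c|cccc}
N&1&2&3&4\\\hline
\Gamma_N&55/63&3/5&14/33&1/3\\
K_N&4.3&4&3.17&9/4
\end{array}
\]

\begin{lemma}\label{real}
Let $\|v\|_2=\|\Delta v\|_2=1$ and $H(\xi)=|\xi|^4+k$. There is $\sigma\in[0,1]$ such that
\[
\|v\|_p^p\le\cC(1-\Gamma_N\sigma^2),\qquad\langle g\rangle^2\le(1+k)\,\sigma^2\langle g^2/H\rangle
\]
for every real odd function $g$ with $|g|\lesssim H$.
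\end{lemma}

\begin{proof}
Define $\kappa\in[0,1]$, $\theta_0\in\R$ and $\sigma$ by
\[
(1+k)\kappa e^{i\theta_0}=\int\big((\Delta v)^2+kv^2\big)dx=\int H(\xi)\hat v(\xi)\hat v(-\xi)\,d\xi,\qquad\sigma^2=1-\kappa^2 .
\]
Let $\Theta(\kappa)=\frac1{2\pi}\int_0^{2\pi}(1+\kappa\cos\theta)^{1+k}d\theta$ and $v_\theta=\sqrt2\re(e^{i\theta}v)$. The mean of $|v_\theta(x)|^p$ over $\theta$ is $\Theta(1)|v(x)|^p$. By \eqref{GN} and the arithmetic--geometric mean inequality,
\[
\|v_\theta\|_p^p\le\cC\Big(\frac{\|\Delta v_\theta\|_2^2+k\|v_\theta\|_2^2}{1+k}\Big)^{1+k}=\cC\big(1+\kappa\cos(2\theta+\theta_0)\big)^{1+k}.
\]
Averaging over $\theta$ gives $\|v\|_p^p\le\cC\,\Theta(\kappa)/\Theta(1)$.

For $N=4,2,1$, the function $\Theta$ equals $1+\frac12\kappa^2$, $1+\frac32\kappa^2$ and $1+5\kappa^2+\frac{15}8\kappa^4\le1+\frac{55}8\kappa^2$, respectively. For $N=3$ it is concave in $\kappa^2$, because $\binom{7/3}{2j}<0$ for $j\ge2$. Hence $\Theta(\kappa)\le\Theta(1)-\frac12\Theta'(1)\sigma^2$, and Wallis' recursion gives $\Theta'(1)/\Theta(1)=k(k+1)/(2k+1)=28/33$. In all four cases $\Theta(\kappa)/\Theta(1)\le1-\Gamma_N\sigma^2$.

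Now write $|\hat v(\pm\xi)|^2=e(\xi)(1\pm o(\xi))$, with $e\ge0$ even and $o\in[-1,1]$ odd. Since $\int He=1+k$, the Cauchy--Schwarz inequality gives
\[
(1+k)^2\kappa^2\le\Big(\int He\sqrt{1-o^2}\Big)^2\le(1+k)\Big(1+k-\int Heo^2\Big).
\]
Thus $\int Heo^2\le(1+k)\sigma^2$. Since $\langle g\rangle=\int geo$ and $\langle g^2/H\rangle=\int eg^2/H$, a second application of Cauchy--Schwarz finishes the proof.
\end{proof}

\begin{lemma}\label{H1}
Every $u\in H^1(\R^N)$ satisfies $\|u\|_p^p\le K_N\,\cC\,\|u\|_2^{8/N-2}\|\nabla u\|_2^4$.
\end{lemma}

\begin{proof}
We use two known sharp inequalities. For $N=1$, the best constant in the present inequality is attained at $\cosh^{-1/4}x$ \cite{Na}. It equals $192\,b^{-4}$, where $b=\int_\R\cosh^{-1/2}x\,dx=5.244\ldots$.

For $N\ge2$, $t>1$ and $t(N-2)\le N$, the sharp scale-invariant bound for $\|u\|_{2t}$ in terms of $\|\nabla u\|_2$ and $\|u\|_{t+1}$ is attained at $(1+|x|^2)^{-1/(t-1)}$ \cite{DD}. Evaluating at these functions gives
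\begin{align*}
N=2:&\quad\|u\|_6^6\le\tfrac1\pi\|\nabla u\|_2^2\|u\|_4^4,\qquad\|u\|_4^4\le\big(\tfrac2{3\pi}\big)^{1/2}\|\nabla u\|_2\|u\|_3^3,\\
N=3:&\quad\|u\|_{14/3}^{14/3}\le\tfrac{4\sqrt{15}}{81\pi}\|\nabla u\|_2^3\|u\|_{10/3}^{5/3},\\
N=4:&\quad\|u\|_4^4\le\tfrac3{32\pi^2}\|\nabla u\|_2^4 .
\end{align*}
Combine these with $\|u\|_{t+1}^{t+1}\le\|u\|_{2t}^t\|u\|_2$. For $N=1,2,3,4$ we obtain the stated inequality with $K_N\cC$ replaced by
\[
192\,b^{-4},\qquad\tfrac2{3\pi^2},\qquad\big(\tfrac{4\sqrt{15}}{81\pi}\big)^{4/3},\qquad\tfrac3{32\pi^2}.
\]
Testing \eqref{GN} on a Gaussian gives $\cC\ge4\pi^{-2}(p/2)^{-N/2}/(N(N+2))$. The quotients of the four constants by this lower bound are $4.202\ldots$, $4$, $3.159\ldots$ and $9/4$.
\end{proof}

We also need the standard compactness property of \eqref{GN}. Partition $\R^N$ into cubes $\Omega$ of diameter $1/4$. Summing $\|u\|_{L^p(\Omega)}^p\lesssim\|u\|_{L^2(\Omega)}^{p-2}\|u\|_{H^2(\Omega)}^2$ gives
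\begin{equation}\label{cube}
\|u\|_p^p\lesssim\|u\|_{H^2}^2\sup_\Omega\|u\|_{L^2(\Omega)}^{p-2}.
\end{equation}

\begin{lemma}\label{comp}
If $\|v_n\|_2=\|\Delta v_n\|_2=1$ and $\|v_n\|_p^p\to\cC$, then a subsequence converges in $H^2$ after translations.
\end{lemma}

\begin{proof}
By \eqref{cube}, suitable translates have a weak limit $v\ne0$. Let $M=\|v\|_2^2$ and $A=\|\Delta v\|_2^2$, both in $(0,1]$. The Brezis--Lieb lemma and \eqref{GN} give $1\le M^kA+(1-M)^k(1-A)$. This forces $M=A=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Assume $\|u\|_2=1$. Put $c=\frac35P(u)$ and $v=e^{-\frac23ic\cdot x}u$, so that $\langle\xi\rangle=c$. After a dilation we may assume $\|\Delta v\|_2=1$. Set
\[
s=|c|^2,\qquad B=\langle|\xi|^2\rangle\le1,\qquad m=\langle|\xi-c|^2\rangle=B-s>0 .
\]
Expanding the product, we find
\begin{align}
\cD(u)&=\big\langle|\xi+\tfrac23c|^2(\xi+\tfrac23c)\cdot(\xi-c)\big\rangle
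=1+\langle|\xi|^2c\cdot\xi\rangle-\tfrac29sB-\tfrac49\langle(c\cdot\xi)^2\rangle-\tfrac43s^2\label{D0}\\
&\ge1+\langle|\xi|^2c\cdot\xi\rangle-2sB+\tfrac43sm.\label{D1}
\end{align}
Let $\tau=(1+k)/(8\Gamma_N\sqrt k)$. We fix $m_0$ and $\alpha$ as in the following table, and put $\beta=\frac73-\frac1{4(1-\alpha)}$ and $\gamma=\min\{\alpha(m_0^{-2}-1),\beta(m_0^{-1}-1)\}$.
\[
\begin{array}{c|cccc}
N&1&2&3&4\\\hline
\frac34\tau\le&0.269&0.332&0.4466&0.5625\\
m_0&1/3&1/3&0.447&0.565\\
\alpha&5/9&5/9&5/9&3/5\\
\gamma\ge&3.54&3.54&2.19&1.27
\end{array}
\]
In each column, $m_0>\frac34\tau$ and $1+\gamma>K_N$.

Case $(i)$: $m\ge m_0$. Let $\Lambda=B+\frac1{2\tau}$ and $g=(c\cdot\xi)(|\xi|^2-\Lambda)$. Then $g^2/H\le s(|\xi|^2-\Lambda)^2/(2\sqrt k)$. By Lemma \ref{real} and Young's inequality,
\[
|\langle g\rangle|\le\Gamma_N\sigma^2+\tau s\big\langle(|\xi|^2-\Lambda)^2\big\rangle=\Gamma_N\sigma^2+\tau s\Big(1-B^2+\frac1{4\tau^2}\Big).
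\]
Since $\langle|\xi|^2c\cdot\xi\rangle=\Lambda s+\langle g\rangle$, inequality \eqref{D1} yields
\begin{equation}\label{case1}
\cD(u)\ge1-\Gamma_N\sigma^2+s\Big[\frac43m-\tau+\tau\Big(B-\frac1{2\tau}\Big)^2\Big]\ge\frac{\|u\|_p^p}{\cC}+\Big(\frac43m_0-\tau\Big)s .
\end{equation}

Case $(ii)$: $m<m_0$. We have
\[
\langle|\xi|^2c\cdot\xi\rangle=sB+\big\langle c\cdot(\xi-c)(|\xi|^2-B)\big\rangle\ge sB-\sqrt{sm(1-B^2)}.
\]
Also $1-sB=1-B^2+m^2+sm$. Hence \eqref{D1} gives
\[
\cD(u)\ge m^2+(1-B^2)+\tfrac73sm-\sqrt{sm(1-B^2)}\ge m^2+\alpha(1-B^2)+\beta m(B-m).
\]
The last expression is concave in $B\in[m,1]$, so it is bounded below by the smaller of its endpoint values. Thus
\[
\cD(u)\ge m^2+\min\{\alpha(1-m^2),\,\beta m(1-m)\}\ge(1+\gamma)m^2 .
\]
Lemma \ref{H1}, applied to $e^{-ic\cdot x}v$, gives $\|u\|_p^p\le K_N\cC m^2\le\frac{K_N}{1+\gamma}\,\cC\,\cD(u)$. This proves \eqref{IGN}.

Now let the ratio of the two sides tend to $1$ along a sequence, normalized as above. Case $(ii)$ does not occur for large $n$. Since $\|u_n\|_p^p\le\cC$, inequality \eqref{case1} gives $c_n\to0$. Then $\cD(u_n)\to1$ by \eqref{D0}, so $\|v_n\|_p^p\to\cC$. Lemma \ref{comp} completes the proof.
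\end{proof}

We call a set $\mathcal A$ of pairs $(\mu,u)$ with $\mu\le0$ and $\|u\|_2\le a^*$ \emph{admissible} if it is closed in $\R\times L^2$, is invariant under translations and the scaling \eqref{scal}, and does not meet $\{0\}\times\cG$. Put $\mathcal B(f)=\|\nabla f\|_2^2-|P(f)|^2/\|f\|_2^2$, which is positive for $f\neq0$.

\begin{corollary}\label{coer}
For every admissible set $\mathcal A$ there is $\delta>0$ with the following property. If $(\mu,u)\in\mathcal A$, $u\in H^2$ and $f=\chi u\in H^2\setminus\{0\}$ with $0\le\chi\le1$, then
\[
\Psi_{\mu,p}(u)\ge\delta\|\Delta u\|_2^2,\qquad\cD(f)+\frac{|\mu|}2\mathcal B(f)-\frac2p\|f\|_p^p\ge\delta\|f\|_p^p .
\]
\end{corollary}

\begin{proof}
Suppose the second inequality fails along a sequence with $\delta_n\to0$. By \eqref{IGN}, we have $\|f_n\|_2\to a^*$, the ratio in Theorem \ref{T3} tends to $1$, and $\mu_n\mathcal B(f_n)/\cD(f_n)\to0$. After applying symmetries, $f_n\to Q\in\cG$ in $H^2$, and therefore $\mu_n\to0$. Moreover $\|u_n-f_n\|_2^2\le\|u_n\|_2^2-\|f_n\|_2^2\to0$. Hence $(0,Q)\in\mathcal A$, a contradiction. The first inequality follows in the same way from \eqref{GN} and Lemma \ref{comp}.
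\end{proof}

\section{The decay in time average}

\begin{proposition}\label{mean}
Let $\mathcal A$ be admissible and $\Lambda,\epsilon>0$. There is $T_0$ with the following property. Let $T\ge T_0$, and let $u\in C([0,T];H^2)$ be a solution with $(\mu,u(t))\in\mathcal A$ and $|\mu|+\|\Delta u(t)\|_2\le\Lambda$ for all $t$. Then
\[
\frac1T\int_0^T\|u(t)\|_p^p\,dt\le\epsilon .
\]
\end{proposition}

\begin{proof}
Let $0<\eta\le\frac12$ and $L\ge1$. Take a smooth radial $\chi$ with $0\le\chi\le1$, equal to $1$ for $|x|\le1-\eta$ and to $0$ for $|x|\ge1$. Put $\chi_{s,c}(x)=\chi((x-c)/s)$ and
\[
\theta(x-y)=\frac1L\int_1^{e^L}\int_{\R^N}\chi_{s,c}^2(x)\chi_{s,c}^2(y)\,\frac{dc\,ds}{s^{N+1}} .
\]
The function $\theta$ is radial and is supported in $|z|\le2e^L$. It satisfies $0\le\theta\lesssim1$ and $|\nabla^i\theta(z)|\le C_\eta L^{-1}(1+|z|)^{-i}$ for $1\le i\le5$. Define $\zeta$ by $\nabla\zeta(z)=z\theta(z)$. Then $\nabla^2\zeta-\theta\,\mathrm{Id}$ and $\nabla^i\zeta$ for $3\le i\le6$ are $O_\eta(1/L)$. The quantity
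\[
\mathcal M(t)=\iint\nabla\zeta(x-y)\cdot\bp(x)\,|u(y)|^2\,dx\,dy
\]
satisfies $|\mathcal M|\lesssim e^L$. By \eqref{mass} and \eqref{mom},
\begin{align*}
\mathcal M'=\iint\theta(x-y)\Big[&\Big(4|\nabla^2u|^2+2|\mu||\nabla u|^2-\frac8p|u|^p\Big)(x)\,|u(y)|^2\\
&-\bp(x)\cdot(4\bj+2|\mu|\bp)(y)\Big]dx\,dy+O_\eta(1/L).
\end{align*}

We insert the definition of $\theta$ and set $f=\chi_{s,c}u$. The mass and momentum densities of $f$ are exactly $\chi_{s,c}^2$ times those of $u$. For $|\nabla^2f|^2$, $|\nabla f|^2$ and the current of $f$, the same is true up to an error bounded by
\[
C_\eta s^{-1}\mathbf 1_{|x-c|\le s}\big(|u|+|\nabla u|+|\nabla^2u|\big)^2 .
\]
These errors contribute $O_\eta(1/L)$. Replacing $\chi_{s,c}^2|u|^p$ by $|f|^p$ costs at most $C\eta$, because $\int(\chi^2-\chi^p)\lesssim\eta$. Therefore
\[
\mathcal M'\ge\frac4L\int_1^{e^L}\!\!\int\|f\|_2^2\Big[\cD(f)+\frac{|\mu|}2\mathcal B(f)-\frac2p\|f\|_p^p\Big]\frac{dc\,ds}{s^{N+1}}-C\eta-\frac{C_\eta}L .
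\]
By Corollary \ref{coer}, the bracket is at least $\delta\|f\|_p^p$. For $s\ge1$, H\"older's inequality and \eqref{cube} give, uniformly in $\eta$,
\[
\int\|f\|_2^2\|f\|_p^p\,\frac{dc}{s^N}\gtrsim\iint_{|x-y|\le1/4}|u(x)|^p|u(y)|^2\gtrsim\sup_\Omega\|u\|_{L^2(\Omega)}^{p+2}\gtrsim\big(\|u\|_p^p\big)^{\frac{p+2}{p-2}} .
\]
Integrating in time and using Jensen's inequality, we obtain
\[
\Big(\frac1T\int_0^T\|u\|_p^p\,dt\Big)^{\frac{p+2}{p-2}}\lesssim\eta+\frac{C_\eta}L+\frac{e^L}T .
\]
Choose $\eta$, then $L$, then $T_0$.
\end{proof}

\section{The existence of minimal solutions}

Let $a_c$ be the infimum of $\limsup_n\|u_n\|_2$ over all sequences of solutions $u_n$, with parameters $\mu_n$ and on compact intervals $I_n$, such that
\begin{equation}\label{bad}
(\mu_n)_+^2|I_n|\to0,\qquad\|u_n\|_{L^p(I_n)}\to\infty .
\end{equation}
Lemma \ref{stab} with $w=0$ gives $a_c>0$, and the standing waves $e^{i\omega t}Q$ give $a_c\le a^*$. By a diagonal argument the infimum is attained. For each $a<a_c$ there are $\eta_a,C_a>0$ such that
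\begin{equation}\label{below}
\|u\|_2\le a,\quad\mu_+^2|I|\le\eta_a\quad\Longrightarrow\quad\|u\|_{L^p(I)}\le C_a .
\end{equation}
In particular, such solutions are global.

Let $\cH$ be the set of pairs $(\mu,f)$ with $\mu\le0$ and $\|f\|_2=a_c$ whose maximal solution has infinite $L^p$ norm both forward and backward in time. By Lemma \ref{stab}, $\cH$ is closed. It is invariant under the flow, translations, the scaling \eqref{scal} and complex conjugation, which reverses time.

\begin{proposition}\label{PS}
Let $u_n$ satisfy \eqref{bad} and $\limsup\|u_n\|_2\le a_c$. Let $s_n\in I_n$, and suppose that the $L^p$ norm of $u_n$ tends to infinity on each side of $s_n$. Then, after scalings and translations, a subsequence of $(\mu_n,u_n(s_n))$ converges to an element of $\cH$.
\end{proposition}

\begin{proof}
Put $f_n=U_{\mu_n}(-s_n)u_n(s_n)$. Lemma \ref{stab} with $w=0$ shows that $\|U_{\mu_n}f_n\|_{L^p(I_n)}\gtrsim1$. By Lemma \ref{inv}, after scalings and space-time translations, we may assume
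\[
0\in I_n,\qquad|I_n|\gtrsim1,\qquad\mu_n\to\mu,\qquad s_n\to s\in[-\infty,\infty],\qquad f_n\rightharpoonup\phi\ne0 .
\]
We may also assume that $I_n$ converges to an interval $I$. By \eqref{bad}, $\mu\le0$.

Suppose that $\|\phi\|_2<a_c$. We also have $\limsup\|f_n-\phi\|_2^2\le a_c^2-\|\phi\|_2^2<a_c^2$. By Lemma \ref{stab} and \eqref{below}, there are $V\in L^p(\R)$ and a sequence $W_n$, bounded in $L^p(I_n)$, such that
\[
V=U_\mu\phi+\cT F(V),\qquad W_n=U_{\mu_n}(f_n-\phi)+\cT_nF(W_n).
\]
We claim that $W_n\to0$ locally in measure. By \eqref{S2}, $\|P_{>K}W_n\|_{L^4L^r}\lesssim K^{-1/2}$. For fixed $K$, the equation shows that the functions $P_{\le K}W_n$ are bounded and equicontinuous. So a subsequence of $W_n$ converges locally in measure to some $W\in L^p(I)$, and $F(W_n)\rightharpoonup F(W)$ in $L^{p'}$. We test the equation for $W_n$ and use Lemma \ref{stab}$(ii)$ for the adjoints. This gives $W=\cT F(W)$, so $W=0$ by uniqueness.

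It follows that
\[
\|F(V+W_n)-F(V)-F(W_n)\|_{L^{p'}(I_n)}\lesssim\big\||V||W_n|^{p-2}+|V|^{p-2}|W_n|\big\|_{L^{p'}(I_n)}\to0 .
\]
By Lemma \ref{stab}$(ii)$, the function $w=V+W_n$ satisfies $\|w-U_{\mu_n}f_n-\cT_nF(w)\|_{L^p(I_n)}\to0$. Lemma \ref{stab}$(i)$ then bounds $\|u_n\|_{L^p(I_n)}$, a contradiction.

Hence $\|\phi\|_2=a_c$ and $f_n\to\phi$ strongly. If $s$ were infinite, the $L^p$ norm of $U_{\mu_n}f_n$ would tend to $0$ on one side of $s_n$, and so would that of $u_n$. Thus $s$ is finite and $u_n(s_n)\to U_\mu(s)\phi$. The limit pair lies in $\cH$ by Lemma \ref{stab}.
\end{proof}

In particular, $\cH\ne\emptyset$. For $f\ne0$ define the frequency scale $\lambda(f)>0$ by
\[
\int\frac{|\xi|}{|\xi|+\lambda(f)}|\hat f|^2d\xi=\frac12\|f\|_2^2 .
\]
It is continuous on $L^2\setminus\{0\}$, and it is multiplied by $L$ under \eqref{scal}. It satisfies $\lambda(f)^2\lesssim\|\Delta f\|_2/\|f\|_2$. By Proposition \ref{PS}, the pairs in $\cH$ with $\lambda(f)=1$ are the translates of a compact set $\mathcal K$. In particular,
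\begin{equation}\label{mu}
|\mu|\lesssim\lambda(f)^2\qquad\text{for }(\mu,f)\in\cH .
\end{equation}

Let $u$ be a solution with $(\mu,u(0))\in\cH$. Define $t_0=0$ and intervals $I_j=[t_j,t_{j+1}]$, $j\in\mathbb Z$, by $\|u\|_{L^p(I_j)}=1$. Put $\lambda_j=\lambda(u(t_j))$, and choose $x_j$ such that
\[
\big(\lambda_j^{-2}\mu,\ \lambda_j^{-N/2}u(t_j,x_j+\cdot/\lambda_j)\big)\in\mathcal K .
\]
The time $t_1$, the state $u(t_1)\in L^2$ and the function $u\mathbf 1_{I_0}\in L^p$ depend continuously on $(\mu,u(0))$. So they range over compact sets when $(\mu,u(0))\in\mathcal K$. Scaling back, we obtain
\begin{equation}\label{const}
|I_j|\sim\lambda_j^{-4},\qquad\lambda_{j+1}\sim\lambda_j,\qquad|x_{j+1}-x_j|\lesssim\lambda_j^{-1}.
\end{equation}
As $K\to\infty$, $P_{>K}\to0$ uniformly on compact subsets of $L^2$ and of $L^{p'}$. Hence \eqref{S2} gives
\begin{equation}\label{omega}
X(K,I_j)\le\omega(\lambda_j/K)\qquad\text{for all }K,
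\end{equation}
where $\omega$ is bounded and nondecreasing, and $\omega(0+)=0$.

\section{The dynamical behavior}

The aim of this section is the following rigidity statement.

\begin{proposition}\label{rig}
Let $\cH'\subset\cH$ be nonempty, closed, and invariant under the flow, translations, scalings and conjugation. Then $\cH'$ contains a pair $(0,Q)$ with $Q\in\cG$.
\end{proposition}

We argue by contradiction, so $\cH'$ is admissible. Implicit constants may depend on $\cH'$.

First we select a solution whose frequency scale is bounded in forward time. Start from any solution in $\cH'$, and let $j_m$ maximize $\lambda_j$ over $|j|\le m$. After reversing time if necessary, we have $j_m\le0$, so $\lambda_j\le\lambda_{j_m}$ for $j_m\le j\le j_m+m$. Normalize the state at $t_{j_m}$ so that it lies in $\mathcal K$, and let $m\to\infty$ along a subsequence. We obtain a solution $u$ in $\cH'$ with
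\[
\lambda_j\le1\qquad\text{for all }j\ge0 .
\]
By \eqref{const}, it is defined on $[0,\infty)$. We fix this solution.

For an interval $I$ and $v=P_{\le K}u$, set
\[
Z_i(K,I)=K^{1/2-i}\|\nabla^iv\|_{L^4L^r(I)},\qquad i=1,2 .
\]
Bernstein's inequality gives $Z_2\lesssim Z_1$ and
\begin{equation}\label{Zsum}
Z_i(K,I)\lesssim\sum_{L\le K}(L/K)^{i-1/2}\,L^{1/2}\|P_{>L}u\|_{L^4L^r(I)} .
\end{equation}

\begin{lemma}\label{rec}
We can write $F(u)=F(v)+h_1+h_2$ in such a way that, on $I$,
\begin{equation}\label{hh}
\|h_1\|_{L^{p'}}\lesssim X^{p-1},\qquad\|h_2\|_{L^{4/3}L^{r'}}+\|P_{>K}F(v)\|_{L^{4/3}L^{r'}}\lesssim K^{1/2}Z_1^2(X+Z_2).
\end{equation}
Consequently, for every $t\in I$,
\begin{equation}\label{R}
X\lesssim\|P_{>K}u(t)\|_2+X^{p-1}+Z_1^2(X+Z_2).
\end{equation}
\end{lemma}

\begin{proof}
Split $F(u)-F(v)$ according to whether $|P_{>K}u|\ge|v|$. Then $|h_1|\lesssim|P_{>K}u|^{p-1}$ and $|h_2|\lesssim|v|^{p-2}|P_{>K}u|$. Since $N\le4$, the Gagliardo--Nirenberg inequality $\|v\|_8\lesssim\|\nabla v\|_r^{N/4}\|v\|_2^{1-N/4}$ holds. Hence
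\[
\big\||v|^{p-2}\big\|_{L^2L^N}\lesssim\|\nabla v\|_{L^4L^r}^2=KZ_1^2 .
\]
As $1/r'=1/r+1/N$, this gives the bound for $h_2$. Next, $|\nabla^2F(v)|\lesssim|v|^{p-2}|\nabla^2v|+|v|^{p-3}|\nabla v|^2$. We have $\|\nabla v\|_q^2\lesssim\|v\|_8\|\nabla^2v\|_r$ for $2/q=1/8+1/r$. Therefore
\[
\|P_{>K}F(v)\|_{r'}\lesssim K^{-2}\|\nabla^2F(v)\|_{r'}\lesssim K^{-2}\|v\|_8^{p-2}\|\nabla^2v\|_r .
\]
This proves \eqref{hh}, and \eqref{R} follows from \eqref{S2}.
\end{proof}

For a finite union $I$ of consecutive intervals $I_j$, let $\mathcal N(I)=\sum_{I_j\subset I}\lambda_j^{3/2}$. The exponent $3/2$ leaves room that we use in Lemma \ref{quasi}.

\begin{lemma}\label{LT}
For every small $\delta>0$ there is $\epsilon>0$ such that $\mathcal N(I)\le(\epsilon K)^{3/2}$ implies
\[
X(K,I)\le\delta,\qquad Z_1(K,I)\lesssim\delta,\qquad\|\nabla P_{\le K}u\|_{L^p(I)}\lesssim K .
\]
The implicit constants do not depend on $\delta$.
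\end{lemma}

\begin{proof}
Choose $\epsilon_1$ with $\omega(\epsilon_1)\le\delta^2$, and put $\epsilon=\epsilon_1\delta^{8/3}$. We argue by induction on the number of intervals in $I$, for all $K$ at once. Let $I'\subset I$ and $L$ satisfy $\mathcal N(I')\le(\epsilon L)^{3/2}$. Then $X(L,I')\le2\delta$. This follows from \eqref{omega} if $I'$ is a single interval, and otherwise from the induction hypothesis after splitting $I'$ into two parts.

Fix $L\le K$. A greedy partition divides $I$ into $O((K/L)^{3/2})$ pieces. Each piece either satisfies $\mathcal N\le(\epsilon L)^{3/2}$ or is a single interval $I_j$. On all pieces $X(L,\cdot)\le2\delta$, except on single intervals with $\lambda_j>\epsilon_1L$. There are at most $(\epsilon K/\epsilon_1L)^{3/2}=\delta^4(K/L)^{3/2}$ of these, and on each of them $X(L,I_j)\lesssim1$. Hence
\[
L^2\|P_{>L}u\|_{L^4L^r(I)}^4\lesssim\delta^4(K/L)^{3/2},\qquad\|P_{>L}u\|_{L^p(I)}^p\lesssim(K/L)^{3/2}.
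\]
By \eqref{Zsum}, $Z_1\lesssim\delta\sum_{L\le K}(L/K)^{1/8}\lesssim\delta$. Likewise
\[
\|\nabla P_{\le K}u\|_{L^p(I)}\lesssim\sum_{L\le K}L(K/L)^{3/(2p)}\lesssim K .
\]
Finally, \eqref{R} and \eqref{omega} give $X(K,I)\le C(\delta^2+\delta^{p-1}+\delta^3)\le\delta$.
\end{proof}

We fix a small $\delta$ and the corresponding $\epsilon$.

\begin{lemma}\label{casc}
We have $\sum_{j\ge0}\lambda_j=\infty$.
\end{lemma}

\begin{proof}
Suppose the sum is finite. Then $\lambda_j\to0$, and Lemma \ref{LT} applies on $I=[0,\infty)$ for all $K\ge K_0$, for some $K_0$. Take $t=t_j$ in \eqref{R}, let $j\to\infty$, and absorb the small terms. We obtain
\begin{equation}\label{cub}
X(K)\lesssim Z_1(K)^2Z_2(K)\qquad(K\ge K_0).
\end{equation}
Splitting $P_{\le K}u$ at frequency $K_0$ gives
\begin{equation}\label{Z0}
Z_i(K)\lesssim(K_0/K)^{i-1/2}+\sum_{K_0\le L\le K}(L/K)^{i-1/2}X(L).
\end{equation}
Let $S_K=\max_{K_0\le L\le K}(L/K_0)^{5/4}X(L)$. Since $Z_1\lesssim\delta$, \eqref{cub} and \eqref{Z0} give $S_K\le C\delta^2(1+S_K)$. Hence $S_K\le1$. Now \eqref{Z0} gives $Z_2=O(K^{-5/4})$ and $Z_1=O(K^{-1/2})$. By \eqref{cub},
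\[
\sup_{t\ge0}\|P_{>K}u(t)\|_2=O(K^{-9/4}).
\]
So $u$ is an $H^2$ solution. For each $K$, \eqref{omega} gives $\|P_Ku(t_j)\|_2\to0$. By dominated convergence, $\|\Delta u(t_j)\|_2\to0$. The conserved energy is therefore $0$, which contradicts Corollary \ref{coer}.
\end{proof}

We next remove the short peaks of the sequence $\lambda_j$. This is a variant of the smoothing in \cite{D2}. Redefine $\lambda_j=\lambda_0$ for $j<0$. For an integer $m\ge2$ let
\[
\nu_j=\max_{j-m<i\le j}\ \min_{i\le l<i+m}\lambda_l .
\]

\begin{lemma}\label{filter}
We have $C^{-m}\lambda_j\le\nu_j\le\lambda_j$. If $\nu_{j+1}\ne\nu_j$, then $\nu_j\sim\nu_{j+1}\sim\lambda_j$, uniformly in $m$. Moreover, for every $n\ge1$,
\[
\sum_{0\le j<n}|\nu_{j+1}-\nu_j|\le2+\frac2m\sum_{0\le j<n}\nu_j .
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{const}. Suppose $\nu_{j+1}>\nu_j$. The window that defines $\nu_{j+1}$ cannot contain $j$, so $\lambda_l>\nu_j$ for $j<l\le j+m$. The window starting at $j$ then shows that $\lambda_j\le\nu_j$. Hence $\lambda_j=\nu_j<\nu_{j+1}\le\lambda_{j+1}$. The case $\nu_{j+1}<\nu_j$ is symmetric.

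For $s\in(0,1)$, the set $\{j:\nu_j>s\}$ is a union of windows of length $m$. Its indicator therefore jumps at most $2+\frac2m\#\{0\le j<n:\nu_j>s\}$ times between $0$ and $n$. Integrate in $s$.
\end{proof}

\begin{lemma}\label{quasi}
There is $C_1$ such that, for every integer $\ell\ge1$, there are a solution $w$ in $\cH'$ and a time $T>0$ with
\[
\int_0^T\|w\|_p^p\,dt=\ell,\qquad\int_0^T\|\Delta w\|_2^2\,dt\le C_1\ell .
\]
\end{lemma}

\begin{proof}
Fix $R\ge1$ and $m\ge\max\{R^{4/3},6\ell\}$. Let $n$ be a large multiple of $\ell$, and put $I=[0,t_n]$. Choose a dyadic $K$ with
\[
\tfrac12\epsilon K<\Big(\sum_{0\le j<n}\lambda_j\Big)^{2/3}\le\epsilon K .
\]
Since $\lambda_j\le1$, Lemma \ref{LT} applies to $K$ and $I$. Put $S=\sum_{0\le j<n}\nu_j$. By Lemmas \ref{casc} and \ref{filter}, as $n\to\infty$ we have $K\to\infty$ and $K/S\to0$. So we may take $n$ so large that
\begin{equation}\label{choice}
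R\le K\le S/R,\qquad\sum_{0\le j<n}|\nu_{j+1}-\nu_j|\le3S/m .
\end{equation}
The implicit constants below do not depend on $R,m,n,\ell$.

\emph{Step 1: a virial inequality.} Let $x(t)$ and $\rho(t)$ be linear on each $I_j$, with $x(t_j)=x_j$ and $\rho(t_j)=R/\nu_j$. Put $v=P_{\le K}u$ and
\[
\zeta=\big(\rho(t)^2+|x-x(t)|^2\big)^{1/2},\qquad\mathcal Q_1=\int\zeta_{jk}\bar v_jv_k,\qquad\mathcal Q_2=\int\zeta_{jk}\bar v_{jl}v_{kl}.
\]
We have $\rho^2\zeta^{-3}\le\nabla^2\zeta\le\zeta^{-1}$ as quadratic forms, and $|\nabla^i\zeta|\lesssim\zeta^{1-i}$. Diagonalizing $\nabla^2\zeta$ shows that $|\zeta_{jk}v_{jk}|^2\le\Delta\zeta\;\zeta_{jk}\bar v_{jl}v_{kl}$. Integration by parts therefore gives
\begin{equation}\label{Q1}
\mathcal Q_1=-\re\int\bar v\,\zeta_{jk}v_{jk}+\frac12\int\Delta^2\zeta\,|v|^2\lesssim\rho^{-1/2}\mathcal Q_2^{1/2}+\rho^{-3}.
\end{equation}
In \eqref{mom} we have $|\mathcal R|\lesssim\rho^{-2}\mathcal Q_1+|\mu|\rho^{-3}+\rho^{-5}$, and $-2\mu\mathcal Q_1\ge0$. The time dependence of $\zeta$ adds the integral of $\partial_t\nabla\zeta\cdot\bp$, where
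\[
\partial_t\nabla\zeta=-\nabla^2\zeta\,\dot x-\dot\rho\,\rho\,\zeta^{-3}(x-x(t)).
\]
By Cauchy--Schwarz, this integral is $O\big((|\dot x|+|\dot\rho|)\rho^{-1/2}\mathcal Q_1^{1/2}\big)$. Using \eqref{Q1} and Young's inequality, we obtain
\begin{equation}\label{vir}
\frac d{dt}\int\nabla\zeta\cdot\bp\ge\mathcal Q_2-\frac C\rho\Big(\|v\|_p^p+\rho^{-4}+\mu^2+|\dot x|^{4/3}+|\dot\rho|^{4/3}\Big)-C\int|\cE|\,G,
\end{equation}
where $G=|\nabla v|+\lambda_j|v|$ on $I_j$.

\emph{Step 2: the error terms.} Bernstein's inequality, \eqref{const} and \eqref{omega} give
\[
\|v\|_{L^4L^r(I_j)}\lesssim|I_j|^{1/4}\lambda_j^{1/2}+\lambda_j^{-1/2}\lesssim\lambda_j^{-1/2}.
\]
Also $\|v\|_{L^p(I_j)}\lesssim1$, and $\sum(\lambda_j^2+\lambda_j^p)\le2\mathcal N(I)\lesssim K^{3/2}$. Together with Lemma \ref{LT}, this yields $\|G\|_{L^4L^r(I)}\lesssim K^{1/2}$ and $\|G\|_{L^p(I)}\lesssim K$. Since $\cE=P_{>K}F(v)-P_{\le K}(h_1+h_2)$, estimate \eqref{hh} gives
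\[
\int_I\int|\cE|\,G\lesssim K .
\]
The boundary terms are $O(K)$ as well, because $|\int\nabla\zeta\cdot\bp|\le\|v\|_2\|\nabla v\|_2$.

On $I_j$ we have $\rho\sim R/\nu_j$ and $|\dot x|\lesssim\lambda_j^3$. By \eqref{mu} and \eqref{const}, the first four terms in the parenthesis in \eqref{vir} contribute $O(\nu_j/R)$ on $I_j$. The last one vanishes on $I_j$ unless $\nu_{j+1}\ne\nu_j$. In that case Lemma \ref{filter} gives $|\dot\rho|\lesssim R\lambda_j^2|\nu_{j+1}-\nu_j|$, and so
\[
\int_{I_j}\frac{|\dot\rho|^{4/3}}\rho\,dt\lesssim R^{1/3}|\nu_{j+1}-\nu_j| .
\]
Put $\alpha_j=\int_{I_j}\int_{|x-x(t)|\le\rho(t)}|\nabla^2v|^2$, so that $\int_{I_j}\mathcal Q_2\gtrsim\nu_j\alpha_j/R$. We integrate \eqref{vir} over $I$ and use \eqref{choice} and $m\ge R^{4/3}$. The result is
\begin{equation}\label{avg}
\sum_{0\le j<n}\nu_j\alpha_j\le CS .
\end{equation}

\emph{Step 3: passage to the limit.} Divide $\{0,\dots,n-1\}$ into blocks $\mathcal J$ of $\ell$ consecutive indices. By \eqref{choice} and $m\ge6\ell$,
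\[
\ell\sum_{\mathcal J}\min_{j\in\mathcal J}\nu_j\ge S-\frac{3\ell S}m\ge\frac S2 .
\]
Comparing with \eqref{avg}, we find a block with $\sum_{j\in\mathcal J}\alpha_j\le2C\ell$.

Rescale and translate $u$ so that this block starts at time $0$ with data in $\mathcal K$. The sum of the $\alpha_j$ is unchanged. In the new variables the frequency cutoff is at least $R$. By \eqref{const}, on the block we have $|x(t)|\le C_\ell$ and $\rho(t)\ge R/C_\ell$.

Now let $R\to\infty$ with $\ell$ fixed. Along a subsequence the data converge in $\mathcal K\cap\cH'$. Let $w$ be the limit solution, and define $T$ by $\int_0^T\|w\|_p^p=\ell$. By continuous dependence, the time lengths of the blocks tend to $T$, and the truncated solutions converge to $w$ in $L^\infty L^2([0,T])$. Weak lower semicontinuity gives $\int_0^T\|\nabla^2w\|_2^2\le2C\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rig}]
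Let $w$ and $T$ be given by Lemma \ref{quasi}, and let $\mu'$ be the parameter of $w$. Since $w(t)\in H^2$ for some $t$, we have $w\in C([0,T];H^2)$, and the energy is conserved. By \eqref{mu}, $|\mu'|\lesssim\|\Delta w(t)\|_2$ for every $t$. Together with Corollary \ref{coer}, this gives $\Psi_{\mu',p}(w)\sim\|\Delta w(t)\|_2^2$.

Rescale so that the energy equals $1$. The two integrals in Lemma \ref{quasi} are unchanged. Now $\|\Delta w(t)\|_2\sim1$, $|\mu'|\lesssim1$ and $\|w(t)\|_p\lesssim1$. Hence $T\sim\ell$ and
\[
\frac1T\int_0^T\|w\|_p^p\,dt\gtrsim1,
\]
with constants independent of $\ell$. For large $\ell$ this contradicts Proposition \ref{mean} with $\mathcal A=\cH'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Proposition \ref{rig} with $\cH'=\cH$ gives $a_c=a^*$. So \eqref{below} holds for every $a<a^*$. Splitting $I$ into intervals with $\mu_+^2|I'|\le\eta_a$ proves $(i)$, and $(ii)$ follows from \eqref{S1}.

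For $(iii)$, take $Q\in\cG$, the data $L^{N/2}Q(Lx)$ and the interval $I=[0,TL^{-4}]$. Undo the scaling and let $L\to\infty$. By Lemma \ref{stab}, the left-hand side of \eqref{bound} tends to $T\|Q\|_p^p$, while $\mu_+^2|I|\to0$. Since $T$ is arbitrary, \eqref{bound} fails for $a=a^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Under either hypothesis, $\|\psi\|_{L^p([0,T))}=\infty$. Given times $t_n\to T$, we can choose compact intervals $I_n\ni t_n$ on which the $L^p$ norm tends to infinity on both sides of $t_n$. If $T<\infty$, we can also arrange that $|I_n|\to0$. Since $a_c=a^*$, Proposition \ref{PS} applies.

Consider the elements of $\cH$ that are limits of scaled translates of $(\mu,\psi(t_n))$ for some $t_n\to T$. Let $\cH'$ consist of these elements and their conjugates. This set is nonempty and closed. It is invariant under the symmetries, and under the flow by Lemma \ref{stab}. By Proposition \ref{rig} it meets $\{0\}\times\cG$. Since $\cG$ is invariant under conjugation, the first assertion follows.

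Finally, let $\mu<0$ and $\psi_0\in H^2$ with $\|\psi_0\|_2=a^*$. By \eqref{GN}, $|\mu|\|\nabla\psi(t)\|_2^2\le2\Psi_{\mu,p}(\psi_0)$. If $\psi$ did not scatter forward, the first assertion would give $L_n\to\infty$, and hence $\nabla Q=0$. This is impossible. The backward direction follows by time reversal.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ba} V. Banica, Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004), 139--170.
\bibitem{BKS} M. Ben-Artzi, H. Koch, J.-C. Saut, Dispersion estimates for fourth order Schr\"odinger equations, C. R. Acad. Sci. Paris S\'er. I Math. 330 (2000), 87--92.
\bibitem{BCGJ} D. Bonheure, J.-B. Casteras, T. Gou, L. Jeanjean, Normalized solutions to the mixed dispersion nonlinear Schr\"odinger equation in the mass critical and supercritical regime, Trans. Amer. Math. Soc. 372 (2019), 2167--2212.
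\bibitem{BL} T. Boulenger, E. Lenzmann, Blowup for biharmonic NLS, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017), 503--544.
\bibitem{CK} M. Christ, A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001), 409--425.
\bibitem{DD} M. Del Pino, J. Dolbeault, Best constants for Gagliardo--Nirenberg inequalities and applications to nonlinear diffusions, J. Math. Pures Appl. 81 (2002), 847--875.
\bibitem{LD} L. Dinh, Finite-time blow-up of radial negative-energy solutions for the mass-critical biharmonic nonlinear Schr\"odinger equation, arXiv:2612.08503.
\bibitem{VD} V. D. Dinh, On the focusing mass-critical nonlinear fourth-order Schr\"odinger equation below the energy space, arXiv:1706.09304.
\bibitem{D1} B. Dodson, Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\ge3$, J. Amer. Math. Soc. 25 (2012), 429--463.
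\bibitem{D2} B. Dodson, Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state, Adv. Math. 285 (2015), 1589--1618.
\bibitem{DM} B. Dodson, J. Murphy, A new proof of scattering below the ground state for the non-radial focusing NLS, Math. Res. Lett. 25 (2018), 1805--1825.
\bibitem{FJMM} A. J. Fern\'andez, L. Jeanjean, R. Mandel, M. Mari\c s, Non-homogeneous Gagliardo--Nirenberg inequalities in $\R^N$ and standing waves for a biharmonic NLS, J. Differential Equations 330 (2022), 1--65.
\bibitem{FIP} G. Fibich, B. Ilan, G. Papanicolaou, Self-focusing with fourth-order dispersion, SIAM J. Appl. Math. 62 (2002), 1437--1462.
\bibitem{IKN} T. Inui, K. Komada, K. Nishimura, Scattering of non-radial solutions for the fourth-order Schr\"odinger equation with $\dot H^{1/2}$-critical and supercritical nonlinearity, arXiv:2610.05802.
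\bibitem{K} V. I. Karpman, Stabilization of soliton instabilities by higher-order dispersion: fourth-order nonlinear Schr\"odinger-type equations, Phys. Rev. E 53 (1996), R1336--R1339.
\bibitem{KS} V. I. Karpman, A. G. Shagalov, Stability of solitons described by nonlinear Schr\"odinger-type equations with higher-order dispersion, Phys. D 144 (2000), 194--210.
\bibitem{KT} M. Keel, T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998), 955--980.
\bibitem{KTV} R. Killip, T. Tao, M. Visan, The cubic nonlinear Schr\"odinger equation in two dimensions with radial data, J. Eur. Math. Soc. 11 (2009), 1203--1258.
\bibitem{KV} R. Killip, M. Visan, Global well-posedness and scattering for the defocusing quintic NLS in three dimensions, Anal. PDE 5 (2012), 855--885.
\bibitem{Ko} K. Komada, Scattering of group-invariant solutions below the ground state for the fourth-order NLS, arXiv:2609.33381.
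\bibitem{P} B. Pausader, Global well-posedness for energy critical fourth-order Schr\"odinger equations in the radial case, Dyn. Partial Differ. Equ. 4 (2007), 197--225.
\bibitem{PS} B. Pausader, S. Shao, The mass-critical fourth-order Schr\"odinger equation in high dimensions, J. Hyperbolic Differ. Equ. 7 (2010), 651--705.
\bibitem{SYZ} J. Sun, S. Yao, H. Zhang, Standing waves with prescribed mass for biharmonic NLS with positive dispersion and Sobolev critical exponent, arXiv:2505.02042.
\bibitem{Na} B. Sz.-Nagy, \"Uber Integralungleichungen zwischen einer Funktion und ihrer Ableitung, Acta Sci. Math. (Szeged) 10 (1941), 64--74.
\bibitem{TVZ} T. Tao, M. Visan, X. Zhang, Minimal-mass blowup solutions of the mass-critical NLS, Forum Math. 20 (2008), 881--919.
\end{thebibliography}

\end{document}
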